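\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bK}{{\bf K}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\mm}{\mathsf m}
\newcommand{\e}{\varepsilon}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\dist}{\operatorname{dist}}
\allowdisplaybreaks

\begin{document}
\title{\textbf{Classification of weakly curved entire fronts for reaction-diffusion systems without a comparison principle}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider reaction-diffusion systems in $\R^N$ which need not be cooperative and in which some components may not diffuse. We start from one spectrally stable planar front, which may be bistable, pushed monostable, or a pulse. We determine all ancient and entire solutions that look locally like this front at each time. They are parametrized by finite measures on the unit sphere, and those that stay weakly curved forever are asymptotically stable. Behind this lies a result on the Cauchy problem: a weakly curved front of any topology follows the level sets of a solution of the linear Helmholtz equation, with an error that is small uniformly in time. As a by-product we obtain the logarithmic delay and the limiting shape of expanding fronts. The results are applied to a buffered system, an epidemic model and activator-inhibitor systems.

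\medskip
\noindent\textbf{AMS Subject Classification:} 35K57; 35B08; 35B35; 35B40; 35C07
\end{abstract}

\section{Introduction}

We study ancient solutions (defined for $t\le t_1$) and entire solutions (defined for all $t$) of the $m$-component system
\begin{equation}\label{rd}
u_t=D\Delta u+f(u),\qquad x\in\R^N,\quad N\ge2,
\end{equation}
where $D={\rm diag}(d_1,\dots,d_m)\ne0$ and $d_i\ge0$. No sign is imposed on the off-diagonal entries of $f'$, so \eqref{rd} need not be cooperative. It is partially degenerate if some $d_i$ vanish.

Entire solutions record the ways in which traveling fronts can interact. For the Fisher--KPP equation, Hamel and Nadirashvili \cite{HN} mixed planar fronts according to a measure and conjectured that every entire solution is a limit of such mixtures. This was recently proved by Guo, Wang and Zhou \cite{GWZ}. Wu and Wang \cite{WW} combined finitely many fronts for monostable systems that are cooperative or lie between two cooperative systems. They left three problems open: uniqueness and stability, general bistable systems, and general partially degenerate systems. For the scalar bistable equation there are conical and pyramidal fronts \cite{HMR,NT,Ta}, and Guo and Wang \cite{GW} constructed and characterized the transition fronts with finitely many facets. For V-shaped fronts of cooperative systems see \cite{Wa}. All these works depend on the comparison principle.

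Much less is known without it. Colliding pulses on the line were constructed by Scheel and Wright \cite{SW}. Kapitula \cite{Ka} proved stability of planar fronts under localized perturbations, and Haragus and Scheel \cite{HS} found the almost flat traveling corners in the plane. De Rijk and van Winden \cite{RW} recently treated small bounded perturbations of a planar front when $D>0$, and showed that a viscous Hamilton--Jacobi equation governs the interface. In these results on $\R^N$ the interface stays near one hyperplane or is a steadily moving corner.

Our aim is to settle the three problems of \cite{WW} for \emph{weakly curved} fronts, using only spectral information on one planar front. The main result (Theorem \ref{T1}) says that the ancient solutions which are locally almost planar at each time are parametrized by measures on the sphere. Nothing is assumed about their global shape, their monotonicity, or the relation between different times. They include closed fronts that contract from infinity and fronts whose shape keeps changing. We also prove stability (Theorem \ref{T2}) and a linear formula for the position of a front that is valid uniformly in time (Theorems \ref{T3} and \ref{T4}). We know of no earlier classification of this kind for systems without a comparison principle.

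The proof has two parts. First, if a solution is close to a planar front on a parabolic cylinder of size $R$, then an exponential of its arrival time solves the Helmholtz equation up to a relative error $R^{-9/4}$. This is a quantitative form of the eikonal-curvature law \cite{Ke}. Second, since $9/4>2$, this error is absorbed by a bounded barrier made from second differences. So the maximum principle, which fails for $u$, can be applied to the arrival time. The modulated variables and the Cole--Hopf transform are used as in \cite{RW}, and the induction on scales is in the spirit of \cite{Sa}. Logarithms of Laplace transforms of measures appear as phases in \cite{MRR} for the forced mean curvature flow, and in \cite{GW,GWZ} for scalar equations.

We illustrate the results with three models, in each of which $d_2=0$ is allowed.

{\bf A. A buffered system} \cite{TS}, in which $w$ is the concentration of bound buffer:
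\begin{equation}\label{mA}
u_t=d_1\Delta u+g(u)+k_1w-k_2u(b-w),\qquad w_t=d_2\Delta w-k_1w+k_2u(b-w).
\end{equation}

{\bf B. An epidemic model} \cite{XZ}, with infection rate $g$:
\begin{equation}\label{mB}
u_t=d_1\Delta u-a_{11}u+a_{12}w,\qquad w_t=d_2\Delta w-a_{22}w+g(u).
\end{equation}

{\bf C. An activator-inhibitor system} of FitzHugh--Nagumo type, which is not cooperative:
\begin{equation}\label{mC}
u_t=\Delta u+g(u)-\beta w,\qquad w_t=d_2\Delta w+\alpha_1u-\alpha_2w .
\end{equation}

Write $u=(u^I,u^{II})$, where $u^{II}$ collects the components with $d_i=0$, and let $J=\partial f^{II}/\partial u^{II}$. Our standing assumptions are the following.
\begin{description}
\item[$\rm(A_0)$] $f$ is smooth, and $c\Phi'=D\Phi''+f(\Phi)$ has a nonconstant solution with $c>0$, $\Phi(-\infty)={\bf0}$ and $\Phi(+\infty)=\bK$. For some $\eta\ge0$ and $\gamma>0$,
\[|\Phi'(\xi)|\le Ce^{-\gamma|\xi|}\omega(\xi),\qquad \omega(\xi):=\min\{1,e^{\eta\xi}\}.\]
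\item[$\rm(A_1)$] Consider $L_k=D(\partial_\xi^2-|k|^2)-c\partial_\xi+f'(\Phi)$ on $\{z:z/\omega\in L^2(\R)\}$. Then $0$ is an isolated, algebraically simple eigenvalue of $L_0$. The rest of the spectrum of $L_0$, and the spectrum of $L_k$ for $k\neq0$, lie in $\{\Re\lambda<0\}$. Moreover $d_\perp:=\int\Psi\cdot D\Phi'>0$, where $\Psi$ is the adjoint null function with $\int\Psi\cdot\Phi'=1$.
\item[$\rm(A_2)$] If some $d_i$ vanish, the eigenvalues of $J({\bf0})$ and $J(\bK)$ have negative real parts.
\end{description}
For bistable fronts and pulses ($\bK={\bf0}$) one takes $\eta=0$, and $\rm(A_1)$ is then the hypothesis of \cite{RW}. Pushed monostable fronts require $\eta>0$.

Section 2 states the results. Section 3 contains the local estimates and Section 4 the proofs of the theorems. Section 5 treats the models, and Section 6 discusses what remains open.

\section{Weakly curved fronts}

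\subsection{Preliminaries}

After a translation we may assume $\Phi(0)\notin\{{\bf0},\bK\}$ and $\Phi'(0)\ne0$. Fix $\ell\in\R^m$ with $\ell\cdot\Phi'(0)=1$. All our solutions stay near the range of $\Phi$, so we may take $f$ compactly supported. The letters $C$ and $\gamma$ denote large and small positive constants.

\begin{definition}
Let $\Omega\subset\R^N$ be open with nonempty boundary, and let $\sigma_\Omega$ be the signed distance to $\partial\Omega$, positive in $\Omega$. The set $\Omega$ is \emph{$\e$-flat} if for each $p\in\partial\Omega$ there is a unit vector $\nu$ with
\[|\sigma_\Omega(x)-\nu\cdot(x-p)|\le\e\qquad\text{for }|x-p|\le1/\e.\]
A function $u_0$ is \emph{$\delta$-close} to $\Omega$ if $|u_0-\Phi(\sigma_\Omega)|\le\delta\,\omega(\sigma_\Omega)$ on $\R^N$. It is \emph{regular} (relative to $\Omega$) if $|\nabla^ju_0|\le A_j\,\omega(\sigma_\Omega)$ for all $j\ge1$.
\end{definition}

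Here $(A_j)$ is any fixed, sufficiently large sequence (see Lemma \ref{reg}), and constants may depend on it. If all $d_i$ are positive, parabolic smoothing supplies regularity, and it can be dropped from all hypotheses.

Put $\kappa=c/(2d_\perp)$ and $E[\theta]=\Delta\theta+\kappa(|\nabla\theta|^2-1)$. Thus $E[\theta]=0$ means that $w=e^{\kappa\theta}$ solves $\Delta w=\kappa^2w$. Let $G$ be the decaying fundamental solution of $\kappa^2-\Delta$. For a nonzero finite positive measure $\mu$ on $S^{N-1}$ and an open set $\Omega$, define
\[
\theta_\mu(x)=\frac1\kappa\log\int_{S^{N-1}}e^{\kappa\nu\cdot x}\,d\mu(\nu),\qquad
\theta_\Omega(x)=\frac1\kappa\log\Big(2\kappa^2\int_\Omega G(x-y)\,dy\Big).
\]
Every positive solution of $\Delta w=\kappa^2w$ in $\R^N$ equals $e^{\kappa\theta_\mu}$ for exactly one $\mu$ \cite{CL}. The function $\theta_\mu$ is convex. Under the probability proportional to $e^{\kappa\nu\cdot x}d\mu(\nu)$, the vector $\nu$ has mean $\nabla\theta_\mu(x)$ and variance $1-|\nabla\theta_\mu(x)|^2$. Hence
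\begin{equation}\label{dirac}
\mu\text{ is a point mass if $|\nabla\theta_\mu|=1$ somewhere, or if $\theta_\mu$ is bounded above on a half-space.}
\end{equation}
For the second claim, let the half-space be $\{e\cdot x<-C\}$ with $|e|=1$. If $\nu\ne e$ were in the support, $\theta_\mu$ would tend to $+\infty$ in the direction $\nu-e$. Finally, for $t_1\in(-\infty,\infty]$ let
\[
\Omega^\mu_t=\{\theta_\mu+ct>0\},\qquad
\cM(\e,t_1)=\{\mu:\ |\nabla\theta_\mu|\ge1-\e\text{ on }\{\theta_\mu\ge-ct_1\}\}.
\]

\subsection{Main results}

\begin{theorem}[Classification]\label{T1}
There is $\delta_*>0$ such that for each $\delta\in(0,\delta_*]$ there are $\e,\e'>0$ with the following properties, for every $t_1\in(-\infty,\infty]$.
\begin{description}
\item[$\rm(i)$] Let $\mu\in\cM(\e,t_1)$. For $t\le t_1$ the sets $\Omega_t^\mu$ are $\delta$-flat. There is a solution $u=U_\mu$ for $t\le t_1$ which is regular and $\delta$-close to $\Omega_t^\mu$ at each time and satisfies
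\begin{equation}\label{trace}
u(x,t)-\Phi(\theta_\mu(x)+ct)\to0\quad\text{if $t\to-\infty$, $|\nabla\theta_\mu(x)|\to1$ and $\theta_\mu(x)+ct$ is bounded.}
\end{equation}
No other solution which is regular and $\delta_*$-close to $\Omega^\mu_t$ at each time satisfies \eqref{trace}.
\item[$\rm(ii)$] Conversely, let $u$ be a solution for $t\le t_1$ such that each $u(\cdot,t)$ is regular and $\e'$-close to some $\e'$-flat set. Then $u=U_\mu$ for exactly one $\mu\in\cM(\e,t_1)$.
\item[$\rm(iii)$] $\cM(\e,\infty)$ consists of the measures supported in some cap $\{\nu\cdot e\ge1-\e\}$, $|e|=1$. For such $\mu$, the solution $U_\mu$ is a function of $x+c'te$ alone if and only if $\mu$ is supported in $\{c'\nu\cdot e=c\}$.
\end{description}
\end{theorem}

If $\mu$ has full support, then $|\nabla\theta_\mu|\to1$ as $|x|\to\infty$. So $\mu\in\cM(\e,t_1)$ for very negative $t_1$, and $U_\mu$ is a closed convex front contracting from infinity. Two antipodal atoms give a head-on collision. These ancient solutions extend to entire ones whenever the Cauchy problem for \eqref{rd} is globally solvable.

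\begin{theorem}[Stability]\label{T2}
There is $\e>0$ with the following property. Let $\mu\in\cM(\e,\infty)$ and $\varpi=\omega(\sigma_{\Omega^\mu_t})$. Let $u$ be a solution for $t\ge0$ with regular initial value. Suppose that at $t=0$ the ratio $|u-U_\mu|/\varpi$ is at most $\e$ and tends to $0$ as $|x|\to\infty$. Then $\sup_x|u-U_\mu|/\varpi\to0$ as $t\to\infty$.
\end{theorem}

\begin{theorem}[Position of the front]\label{T3}
For each $\delta>0$ there is $\e>0$ with the following property. Let $\Omega$ be $\e$-flat, and let $u(\cdot,0)$ be regular and $\e$-close to $\Omega$. Let $T\in(1/c,\infty]$ be such that $|\nabla\theta_\Omega|\ge1-\e$ on $\{-cT\le\theta_\Omega\le-1\}$. Then $u(\cdot,t)$ is $\delta$-close to $\{\theta_\Omega+ct>0\}$ for $0\le t\le T$.
\end{theorem}

Note that $\e$ depends neither on $T$ nor on the shape of $\Omega$. The next result extends the scalar theorems of \cite{Ro,Ya} to general systems.

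\begin{theorem}[Expanding fronts]\label{T4}
Let $\Omega$ be bounded, convex and $\e$-flat, and let $u(\cdot,0)$ be regular and $\e$-close to $\Omega$. If $\e$ is small, there is a continuous function $\varsigma$ on $S^{N-1}$ such that
\[
u(x,t)-\Phi\Big(ct-|x|-\frac{(N-1)d_\perp}{c}\log t+\varsigma\big(x/|x|\big)\Big)\to0\qquad\text{as }t\to\infty,
\]
uniformly on sets where the argument of $\Phi$ is bounded.
\end{theorem}

\section{Solutions near a planar front}

In the moving coordinates $\xi=\nu\cdot x+ct$ and $y\in\nu^\perp=\R^n$, $n=N-1$, system \eqref{rd} reads
\begin{equation}\label{mf}
u_t+cu_\xi=D\Delta u+f(u).
\end{equation}
Its linearization at $\Phi$ is $L=D\Delta-c\partial_\xi+f'(\Phi)$. For functions of $(y,t)$ alone, $\nabla$ and $\Delta$ act in $y$. We put $\jx=(1+\xi^2)^{1/2}$, $j_0=5N+25$, and
\[
Q_r=\{|\xi|<r,\ |y|<r,\ -r^2<t\le0\},\quad \varrho=1+|\xi|+|y|+|t|^{1/2},\quad |z|_j=\frac1{\omega(\xi)}\sum_{|\alpha|\le j}|\partial^\alpha z|,
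\]
where $\partial^\alpha$ involves all the variables $(\xi,y,t)$. We fix a large minimal radius $r_1$.

\subsection{The linearized system}

\begin{lemma}\label{spec}
{\rm(i)} There is a cutoff $\chi_0\in C_c^\infty(\R^n)$, equal to $1$ near $0$, on whose support $L_k$ has a simple eigenvalue $\lambda(k)=-d_\perp|k|^2+O(|k|^4)\le-d_\perp|k|^2/2$. It has an eigenfunction $\phi_k=\Phi'-|k|^2\phi^{(1)}+O(|k|^4)$ and an adjoint eigenfunction $\psi_k$ with $\ell\cdot\phi_k(0)=\int\psi_k\cdot\phi_k=1$. These are smooth in $(k,\xi)$, with derivatives $O(e^{-\gamma|\xi|}\omega)$ and $O(e^{-\gamma|\xi|}/\omega)$ respectively. For all $k$,
\begin{equation}\label{gap}
\big\|e^{tL_k}-\chi_0(k)e^{\lambda(k)t}\phi_k\otimes\psi_k\big\|\le Ce^{-\gamma t}.
\end{equation}
{\rm(ii)} If $B,B'\subset\R^N$ are unit balls at distance $\rho$, then
\[\|1_Be^{t(D\Delta+f'({\bf0}))}1_{B'}\|_{L^2\to L^2}\le Ce^{(c\eta-\gamma)t-(\eta+\gamma)\rho}.\]
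The same holds with $\bK$ in place of ${\bf0}$ and $0$ in place of $\eta$.
\end{lemma}

\begin{proof}
(i) By $\rm(A_0)$ and $\rm(A_2)$, the propagator of $\dot z=J(\Phi(\xi+ct))z$ decays exponentially, uniformly in $\xi$. As $\omega$ is nondecreasing, the diagonal block $-c\partial_\xi+J(\Phi)$ of $L_k$ has a bounded resolvent on a half-plane $\Re\lambda\ge-\gamma$. On this half-plane the resolvent of the other diagonal block tends to $0$ as $|\lambda|+|k|\to\infty$. The off-diagonal blocks are bounded. So $(\lambda-L_k)^{-1}$ exists and is uniformly bounded there for large $|\lambda|+|k|$.

On the remaining compact set we use $\rm(A_1)$ and analytic perturbation theory for $L_k=L_0-|k|^2D$. The Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN}, applied to the direct integral over $k$, gives \eqref{gap}. The simple eigenvalue persists when $\omega$ is replaced by $\omega e^{\pm\gamma\jx}$. Since $c\ne0$, the eigenvalue problems are regular ordinary differential equations, and the pointwise bounds follow.

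(ii) For $\zeta\in\R^N$ and $\eta'$ near $\eta$, consider the matrix
\[\mathcal A=(i\zeta+\eta'\nu)\cdot(i\zeta+\eta'\nu)\,D+f'({\bf0})-c\eta.\]
For $\eta'=\eta$ its eigenvalues, up to an imaginary shift, lie in the essential spectrum of some $L_k$. So they have negative real parts. For large $|\zeta|$, a block diagonal Lyapunov function and $\rm(A_2)$ give uniform decay of $e^{t\mathcal A}$. Hence $|e^{t\mathcal A}|\le Ce^{-\gamma t}$ for all $\zeta$ and all $\eta'$ near $\eta$. Now apply Plancherel's theorem with the weight $e^{-\eta'\nu\cdot x}$, where $\eta'>\eta$ and $\nu$ points from $B$ to $B'$. The argument for $\bK$ is the same.
\end{proof}

We have $L_0\phi^{(1)}=(d_\perp-D)\Phi'$ and $\ell\cdot\phi^{(1)}(0)=0$. Let $p(y,t)$ be a polynomial of parabolic degree at most $2$ with $p_t=d_\perp\Delta p$. Then $Z_p=p\Phi'+\Delta p\,\phi^{(1)}$ solves $z_t=Lz$.

\begin{lemma}\label{lin}
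Let $r\ge r_1$. Suppose that $z_t-Lz=F$, $|z|_{j_0}\le1$ and $|F|_0\le r^{-5/2}\varrho^{1/2}\jx^2$ in $Q_r$. Then there is such a polynomial $p$, with $|\nabla^jp(0)|\le Cr^{-j}$ for $j\le2$, for which
\[|z-Z_p|_2(\xi,0,0)\le C(\jx/r)^{9/4}\qquad\text{for }|\xi|\le r/2.\]
\end{lemma}

\begin{proof}
Let $\chi$ be a product of cutoffs in $\xi/r$, $y/r$ and $t/r^2$. We take it equal to $1$ on $Q_{3r/4}$ and to $0$ near the parabolic boundary of $Q_r$. Then
\[(\partial_t-L)(\chi z)=F_0+\nabla_y\cdot F_1,\qquad F_1=-2Dz\nabla_y\chi,\qquad |F_0|_0\le Cr^{-5/2}\varrho^{1/2}\jx^2 .\]
Here we used that $\chi_\xi$ is supported where $\jx\ge3r/4$. Also $|F_1|_1\le C/r$, and $F_1$ is supported in $|y|\ge3r/4$. We evaluate Duhamel's formula for $|y|\le1$ and $-1\le t\le0$. Split $e^{tL}=S^c(t)+S^d(t)$, where $S^c$ has the symbol $\chi_0e^{\lambda t}\phi_k\otimes\psi_k$.

If a smooth symbol $a$ vanishes to order $j$ at $0$, then scaling and integration by parts give, for every $l$,
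\begin{equation}\label{ker}
\Big|\int e^{ik\cdot y+\lambda(k)\tau}\chi_0(k)a(k)\,dk\Big|\le C_l(1+\tau)^{-(n+j)/2}\big(1+|y|/\sqrt{1+\tau}\big)^{-l}.
\end{equation}
For unit balls at distance $\rho$ we claim that, in the weighted $L^2$ norm,
\[\|1_BS^d(\tau)1_{B'}\|\le C_l(1+\tau+\rho)^{-l}.\]
For $\rho\le\tau^2$ this follows from \eqref{gap}. For $\rho\ge\tau^2$ it follows from \eqref{ker} and the bound $\|1_Be^{\tau L}1_{B'}\|\le Ce^{C\tau-\rho}$, which is the energy estimate with an exponential weight. Thus $S^d$ contributes at most $C(\jx/r)^{5/2}\omega(\xi)$ in $L^2(B_1(\xi,0))$. By \eqref{ker}, the same bound holds for the contribution of $S^c$ from source times in $[-2,t]$.

For source times $-\tau$ with $2\le\tau\le r^2$, expand
\[e^{ik\cdot y+\lambda(k)t}\phi_k(\xi)=Z_{p_k}+O(|k|^3)\,\omega(\xi),\qquad p_k=1+ik\cdot y-\tfrac12(k\cdot y)^2-d_\perp|k|^2t .\]
The remainder is smooth in $k$. By \eqref{ker} and the decay of $\omega\psi_k$, a term of order $j\le3$ in $k$ receives from $F_0$ and $F_1$ at most
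\[
C\int_2^{r^2}\tau^{-j/2}\,\tau^{1/4}r^{-5/2}\,d\tau+C\int_2^{r^2}\tau^{-(j+1)/2}(\sqrt\tau/r)^{4}\,r^{-1}\,d\tau\le Cr^{-\min\{j,5/2\}}.
\]
The terms with $j\le2$ define $p$. So on $B_1(\xi,0)\times(-1,0)$, the function $z-Z_p$ is $O((\jx/r)^{5/2}\omega)$ in $L^2$ and $O(\omega)$ in $C^{j_0}$. Our choice of $j_0$ gives $\|\cdot\|_{C^2}\le C\|\cdot\|_{L^2}^{9/10}\|\cdot\|_{C^{j_0}}^{1/10}$, and the lemma follows.
\end{proof}

\subsection{The nonlinear system}

Let $u_i$ be close to $\Phi$ in $C^1$. Define the small function $h_i(y,t)$ and the remainder $v_i$ by
\[\ell\cdot u_i(-h_i,y,t)=\ell\cdot\Phi(0),\qquad v_i(\xi,y,t)=u_i(\xi-h_i,y,t)-\Phi(\xi).\]
Put $g=h_1-h_2$, $v=v_1-v_2$ and $\mathcal R[h]=h_t-d_\perp\Delta h-\frac c2|\nabla h|^2$.

\begin{proposition}\label{tube}
There are $\delta_0,M>0$ with the following property. Let $r\ge2r_1$, and let $u_1,u_2$ solve \eqref{mf} in $Q_r$ with $|u_i-\Phi|_{j_0+1}\le\delta_0$ and $|u_1-u_2|_{j_0}\le\mm$. Then at $y=0$, $t=0$,
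\begin{gather}
r|\nabla g|+r^2\big(|g_t|+|\nabla^2g|\big)\le M\mm,\qquad |v|_2\le M\mm\,r^{-2}\jx^2\quad(|\xi|\le r/2),\label{t1}\\
|\mathcal R[h_1]-\mathcal R[h_2]|+|\nabla g_t|+|g_{tt}|\le M\mm\,r^{-9/4}.\label{t2}
\end{gather}
\end{proposition}

\begin{proof}
The implicit function theorem gives the crude bounds $\|g\|_{C^{j_0}}+|v|_{j_0}\le C\mm$. They prove the claim for $r\le8r_1$ if $M$ is large. We assume it for the radius $r/4$, with $M\delta_0\le1$, and prove it for $r$. Below, $C$ does not depend on $M$.

Apply \eqref{t1} with radius $r/4$ around each point $(0,y,t)\in Q_{r/2}$, and use the crude bound for $|\xi|\ge r/8$. In $Q_{r/2}$ this gives
\begin{equation}\label{ind}
r|\nabla g|+r^2\big(|g_t|+|\nabla^2g|\big)+r^2\jx^{-2}|v|_2\le CM\mm .
\end{equation}
The pairs $(u_i,\Phi)$ give the same bounds for $h_i$ and $v_i$, with $\delta_0$ in place of $\mm$. In particular $|v_i|\le C\delta_0\min\{1,Mr^{-2}\jx^2\}\le CM\delta_0\jx/r$.

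Insert $u_i=(\Phi+v_i)(\xi+h_i,y,t)$ into \eqref{mf} and subtract. With $b=|\nabla h_1|^2-|\nabla h_2|^2$ we obtain
\begin{gather*}
(\partial_t-L)(g\Phi'+v)=b\,D\Phi''+F_*,\\
F_*=f(\Phi+v_1)-f(\Phi+v_2)-f'(\Phi)v+\mathcal B(h_1,v_1)-\mathcal B(h_2,v_2),\\
\mathcal B(h,v)=-h_tv_\xi+D\big(\Delta h\,v_\xi+|\nabla h|^2v_{\xi\xi}+2\nabla h\cdot\nabla_yv_\xi\big).
\end{gather*}
By \eqref{ind}, $|F_*|_0\le CM^2\delta_0\mm\,r^{-3}\jx^3$. Let $b_0=b(0,0)$. The bounds on $g_t$ and $\nabla^2g$ give, by interpolation, $|\nabla g-\nabla g(0,0)|\le CM\mm\,r^{-2}\varrho$, and likewise for $h_i$. Hence
\[|b_0|\le CM^2\delta_0\mm\,r^{-2},\qquad |b-b_0|\le CM^2\delta_0\mm\,r^{-3}\varrho .\]
A direct computation gives $(\partial_t-L)\big((ct-\xi)\Phi'\big)=2D\Phi''$. So
\[z=g\Phi'+v-\tfrac12b_0(ct-\xi)\Phi'\qquad\text{solves}\qquad z_t-Lz=(b-b_0)D\Phi''+F_* .\]
Put $\mm'=C(1+M^2\delta_0)\mm$. Then $z/\mm'$ satisfies the hypotheses of Lemma \ref{lin} in $Q_{r/2}$. Let $p/\mm'$ be the resulting polynomial, and write
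\begin{equation}\label{zz}
z-Z_p=\big(g-\tfrac c2b_0t-p\big)\Phi'+v+\tfrac12b_0\xi\Phi'-\Delta p\,\phi^{(1)} .
\end{equation}
Since $\ell\cdot v=0$ at $\xi=0$, we have $\ell\cdot(z-Z_p)=g-\frac c2b_0t-p$ there. The derivatives of this function up to order two are therefore $O(\mm'r^{-9/4})$ at the origin. This gives \eqref{t2} and the first half of \eqref{t1}, with $C\mm'$ on the right. Then \eqref{zz} gives the bound on $v$ for $|\xi|\le r/4$, and the crude bound covers the rest. The induction closes if $M$ is large and $\delta_0=M^{-2}$.
\end{proof}

In the fixed frame write $x=a\nu+y$. The set $\{\ell\cdot u_i=\ell\cdot\Phi(0)\}$ reaches $x$ at the time $-\vartheta_i(x)/c$, where
\begin{equation}\label{arr}
\vartheta_i=a+h_i(y,-\vartheta_i/c).
\end{equation}
For $u_i=\Phi$ we have $\vartheta_i=a$ and $E[\vartheta_i]=0$.

\begin{corollary}\label{cor}
In Proposition \ref{tube}, suppose that $r\ge8r_1$, that $h_1(0,0)=h_2(0,0)=0$, and that the solutions extend smoothly past $t=0$. Then at $x=0$,
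\[|E[\vartheta_1]-E[\vartheta_2]|\le C\mm\,r^{-9/4},\qquad|\nabla\vartheta_1-\nabla\vartheta_2|\le C\mm/r .\]
Moreover $|u_1-u_2|_0\le C\mm\varrho/r$ in $Q_{r/2}$.
\end{corollary}

\begin{proof}
Drop the index and put $\beta=1+h_t/c$. Differentiating \eqref{arr} gives $\nabla\vartheta=(1,\nabla h)/\beta$ and
\[\beta\Delta\vartheta=\Delta h-\frac{2\nabla h_t\cdot\nabla h}{c\beta}+\frac{(1+|\nabla h|^2)h_{tt}}{c^2\beta^2}.\]
Since $\kappa=c/(2d_\perp)$, the quantity $E[\vartheta]+\mathcal R[h]/d_\perp$ is a linear combination of $\nabla h_t$, $h_{tt}$, $h_t^2$, $h_t\Delta h$ and $h_t|\nabla h|^2$. The coefficients are smooth functions of $(\nabla h,h_t)$. Now use \eqref{t1} and \eqref{t2} for the pairs $(u_1,u_2)$ and $(u_i,\Phi)$. The last claim follows from \eqref{ind} and $g(0,0)=0$.
\end{proof}

\section{Proofs of Theorems \ref{T1}--\ref{T4}}

In this section $o(1)$ denotes a quantity that tends to $0$ with $\e$, uniformly, when the other parameters are fixed.

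\subsection{Phases}

A \emph{phase} is a pair $(\theta,s_*)$ of one of two kinds. Either $\theta=\theta_\mu$ and $s_*\in(-\infty,\infty]$, or $\theta=\theta_\Omega$ with $\Omega$ $\e$-flat and $s_*=0$. We write
\[s=s_*-\theta,\quad t_0=(1-s_*)/c,\quad\Omega_t=\{\theta+ct>0\},\quad\sigma(x,t)=\sigma_{\Omega_t}(x),\quad\varpi=\omega(\sigma).\]
Negative powers of $s$ are read as $0$ if $s_*=\infty$.

We have $G(x)=e^{-\kappa\varphi(|x|)}$, where $1\le\varphi'(\rho)\le1+C/\rho$ and $|\varphi''(\rho)|\le C/\rho^2$ for $\rho\ge1$. A flat set contains a unit ball near each of its boundary points. Hence, outside $\Omega$,
\[\theta_\Omega=-\dist(\cdot,\Omega)+O\big(\log(2+\dist(\cdot,\Omega))\big).\]
If $\Omega$ is a half-space, $\theta_\Omega$ is an increasing function of $\sigma_\Omega$, equal to $\sigma_\Omega$ outside $\Omega$. So dominated convergence and interior estimates give, for fixed $T$,
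\begin{equation}\label{layer}
\sigma(\cdot,t)=\sigma_\Omega+ct+o(1)\ \ (0\le t\le T),\qquad|\nabla\theta_\Omega|=1+o(1)\ \text{ on }\{-cT\le\theta_\Omega\le-1\}.
\end{equation}

For both kinds of phase, $e^{\kappa\theta}$ is an integral of functions $e^{\kappa\theta_y}$ against a positive measure. Here $\theta_y(x)=y\cdot x$ with $|y|=1$, or $\theta_y(x)=-\varphi(|x-y|)$ with $y\in\Omega$. Let $s=s(x)\ge S_0$, with $S_0$ large, so that $|x-y|\ge s/2$ in the second case. On $B(x,s/4)$ we then have $1\le|\nabla\theta_y|\le1+C/s$ and $|\nabla^2\theta_y|\le C/s$. Consequently
\begin{equation}\label{ph}
E[\theta]=0,\qquad|\nabla\theta|\le1+C/s,\qquad-C/s\le\nabla^2\theta\le C\qquad\text{on }B(x,s/4).
\end{equation}
Put $p_y=\nabla\theta_y(x)$. For a unit vector $\nu$ and $0\le a\le s/4$ we also have
\begin{equation}\label{axis}
\theta_y(x+a\nu)\ge\theta_y(x)+a-4a\big(1-\nu\cdot p_y/|p_y|\big).
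\end{equation}
In the second case this follows from $|y-x-a\nu|\le|y-x|-a+2a(1-\nu\cdot p_y/|p_y|)$ and $1\le\varphi'\le2$. By \eqref{ph} we have the following \emph{compactness property}. If $s(x_i)\to\infty$ along a sequence of phases, or if they are all of the first kind, then a subsequence of $\theta_i(x_i+\cdot)-\theta_i(x_i)$ converges in $C^2_{\rm loc}$ to some $\theta_\mu$.

For $s(x)\ge S_0$ and $0\le r\le s/4$, set
\[V_r(x)=\sum_{i=1}^N\big[\theta(x+re_i)+\theta(x-re_i)-2\theta(x)\big]+C_*r^2/s(x).\]
We choose $C_*$ so large that $V_r-r^2/s$ is nonnegative and convex in $r$. Fix a small $\delta_1$ (see Lemma \ref{near}) and define the \emph{flatness radius} $R(x)$ by $V_{R(x)}(x)=\delta_1$. Then $R^2\le\delta_1s$. If $s_*=\infty$ and $\mu$ is a point mass, we put $R=\infty$.

\begin{lemma}\label{flat}
Let $1\le r\le R(x)$, $p=\nabla\theta(x)$ and $\nu=p/|p|$. Then $|p-\nu|\le C\delta_1/r^2$, and
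\[|\theta(x+a\nu+z)-\theta(x)-a-\nu\cdot z|\le C\delta_1\qquad\text{for }0\le a\le cr^2,\ |z|\le r/\sqrt N.\]
For $a=0$ the bound improves to $C\delta_1|z|/r$. The constant $C$ does not depend on $\delta_1$.
\end{lemma}

\begin{proof}
The function $\theta(x+z)-\theta(x)-p\cdot z+C|z|^2/s$ is convex and nonnegative, and it is at most $C\delta_1$ at $z=\pm re_i$. So it is at most $C\delta_1|z|/r$ for $|z|\le r/\sqrt N$.

Let $\pi$ be the probability in $y$ obtained by weighting the mixture with $e^{\kappa\theta_y(x)}$, so that $p=\int p_y\,d\pi$. Then
\[e^{\kappa(\theta(x+z)-\theta(x)-p\cdot z)}\ge e^{-C|z|^2/s}\int e^{\kappa(p_y-p)\cdot z}\,d\pi .\]
Adding the cases $z=\pm re_i$ gives $1-|p|^2\le\int|p_y-p|^2d\pi\le C\delta_1/r^2$. With \eqref{ph}, this proves the bound on $p-\nu$ and the case $a=0$.

The upper bound for $a>0$ follows from $|\nabla\theta|\le1+C/s$ and $r^2\le\delta_1s$. By Jensen's inequality and \eqref{axis},
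\[\theta(x+a\nu)\ge\theta(x)+a-4a(1-|p|+C/s)\ge\theta(x)+a-C\delta_1 .\]
The lower bound at $x+a\nu+z$ follows from this, the upper bound at $x+a\nu-z$, and $\nabla^2\theta\ge-C/s$.
\end{proof}

We call a phase \emph{$\e$-admissible up to $t_1$} if $|\nabla\theta|\ge1-\e$ on $\mathcal W=\{-ct_1\le\theta\le s_*-1\}$. By compactness, \eqref{dirac} and \eqref{layer}, such phases have the following properties.
\begin{itemize}
\item $|\nabla\theta|=1+o(1)$ on $\mathcal W$, and $\Omega_t$ is $o(1)$-flat for $t_0\le t\le t_1$.
\item For each $r_0$, we have $R\ge r_0$ on $\mathcal W\cap\{s\ge S\}$ if $S$ is large and $\e$ is small.
\end{itemize}
Following the gradient flow of $\theta$ in $\mathcal W$, we also get, for all $x$,
\begin{equation}\label{speed}
\sigma(x,t)-\sigma(x,t')=(1+o(1))\,c\,(t-t')\qquad(t_0\le t'<t\le t_1).
\end{equation}
When $s_*=\infty$, compactness and Lemma \ref{flat} show that $R\to\infty$ if and only if $|\nabla\theta|\to1$.

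\subsection{A maximum principle}

Let $\cL=\Delta+2\kappa\nabla\theta\cdot\nabla$. Where $E[\theta]=0$ we have
\begin{equation}\label{Lid}
\cL(we^{-\kappa\theta})=(\Delta w-\kappa^2w)e^{-\kappa\theta},\qquad\cL\theta=\kappa(1+|\nabla\theta|^2).
\end{equation}
We call a continuous function \emph{superharmonic} if at each point it is touched from above by a smooth function $\tilde H$ with $\cL\tilde H\le0$ at that point.

\begin{lemma}\label{mp}
Let $\cD=\{a\le\theta\le b\}$, where $-\infty\le a<b<\infty$ and $b\le s_*-S$ with $S\ge S_0$. Let $q$ be bounded and continuous on $\cD$, and $C^2$ inside with $|\cL q|\le MR^{-9/4}$. Let $H\ge0$ be superharmonic, with $|q|\le H$ on $\{\theta=b\}$. Then
\begin{equation}\label{mp1}
|q|\le H+CM\big(R^{-1/4}+S^{-1/8}\big)+\|q\|_\infty e^{-\kappa(\theta-a)}.
\end{equation}
If $s_*=\infty$, we may take $S=\infty$. If moreover $a$ is finite and $q\to0$ as $\min\{\theta,R\}\to\infty$, we may take $b=\infty$ and $H=0$.

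Finally, suppose in addition that $H$ is constant, $b-a\ge1/\kappa$, and $R\ge r_0\ge1$, $|\nabla\theta|\ge1/2$, $|\nabla q|\le M/r_0$ on $\cD$. Then
\begin{equation}\label{mp2}
\|q\|_\infty\le CH+CM\big(r_0^{-1/4}+S^{-1/8}\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the barrier.} Let $B_r=r^{-1/4}(\delta_1+V_r)$ and $B=\inf_{0<r\le s/4}B_r$, with $B=0$ if $R=\infty$. By convexity, $r\partial_rV_r\ge V_r$, so $B_r$ increases for $r\ge R$. At a minimizing $r$ we have $r\partial_rV_r=(\delta_1+V_r)/4$. It follows that $R/16\le r\le R$ and $\delta_1R^{-1/4}\le B\le2\delta_1R^{-1/4}$. In particular $B$ is continuous, and $B_r$ touches it from above at $x$.

Since $\theta$ and its translates solve $E=0$,
\[\cL\big(\theta(\cdot+z)-\theta\big)=-\kappa|\nabla\theta(\cdot+z)-\nabla\theta|^2 .\]
At the minimizing $r$,
\[\frac{\delta_1}{4r}\le\partial_rV_r\le\sum_{i,\pm}|\nabla\theta(x\pm re_i)-\nabla\theta(x)|+\frac{2C_*r}{s}.\]
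Also $\cL(1/s)\le C/s^2$ and $r^2\le s$. Together these give, at $x$,
\begin{equation}\label{bar}
-\cL B_r\ge\gamma R^{-9/4}-Cr^{7/4}s^{-2}\ge\gamma R^{-9/4}-Cs^{-9/8}.
\end{equation}
By \eqref{Lid}, $\cL s^{-1/8}\ge\frac\kappa8s^{-9/8}$. So for a suitable $C$, the function $\tilde B=B+C(S^{-1/8}-s^{-1/8})\ge0$ satisfies $-\cL\tilde B\ge\gamma R^{-9/4}$ in the sense of touching from above.

\emph{Step 2: comparison.} We may assume $M>0$. Put $W=H+2\gamma^{-1}M\tilde B+\|q\|_\infty e^{-\kappa(\theta-a)}$. Then $q\le W$ on $\partial\cD$, and inside, in the same sense,
\begin{equation}\label{strict}
\cL(q-W)\ge MR^{-9/4}+\kappa^2\|q\|_\infty e^{-\kappa(\theta-a)} .
\end{equation}
Let $\Gamma=\log(1+|x|^2)$, so that $\cL\Gamma\le C$. If $b<\infty$, then $\cL(\Gamma+C'(b-\theta))<0$ for large $C'$. Hence $q-W-\beta(\Gamma+C'(b-\theta))$ has no positive maximum for any $\beta>0$, and so $q\le W$.

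If $b=\infty$ and $\sup(q-W)>0$, then for small $\beta$ the function $q-W-\beta\Gamma$ has an interior maximum. At that point $q$ is bounded below independently of $\beta$, so $\min\{\theta,R\}$ is bounded above. The right side of \eqref{strict} is then bounded below by a positive constant, while the left side is at most $C\beta$. This is impossible for small $\beta$. The same argument applies to $-q$, and \eqref{mp1} follows.

Under the last set of assumptions, the gradient flow of $\theta$ joins each point of $\cD$ to $\{\theta\ge a+1/\kappa\}$ by a path of length at most $2/\kappa$. On that set the last term of \eqref{mp1} is at most $\|q\|_\infty/e$, and it can be absorbed. This gives \eqref{mp2}.
\end{proof}

Note that by \eqref{bar}, $B$ itself is superharmonic when $s_*=\infty$.

\subsection{Solutions close to a moving front}

\begin{lemma}\label{short}
Let $\Omega$ be $\e$-flat and let $u(\cdot,0)$ be $\delta$-close to $\Omega$. Then for $0\le t\le T$,
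\[|u-\Phi(\sigma_\Omega+ct)|\le C_T(\delta+\e)\,\omega(\sigma_\Omega).\]
\end{lemma}

\begin{proof}
Let $\tilde\sigma$ be a symmetric mollification of $\sigma_\Omega$ at unit scale. Its derivatives are bounded. On $\{|\sigma_\Omega|\le1/(2\e)\}$, the quantities $\tilde\sigma-\sigma_\Omega$, $|\nabla\tilde\sigma|-1$ and $\nabla^2\tilde\sigma$ are $O(\e)$. Elsewhere $|\Phi'|+|\Phi''|\le C_T\e\,\omega$. So $\Phi(\tilde\sigma+ct)$ solves \eqref{rd} up to an error $C_T\e\,\omega(\sigma_\Omega)$. Since $\log\omega(\sigma_\Omega)$ is Lipschitz, Gronwall's inequality applies in the weighted supremum norm.
\end{proof}

For the next three lemmas, fix a phase that is $\e$-admissible up to $t_1$, with $\e$ small, and let $t_2\le t_1$. Let $u,u_1,u_2$ be solutions that are $\delta$-close to $\Omega_t$ for $t_0\le t\le t_2$, where $\delta\le\delta_*$ and $\delta_*$ is small. We assume that they are regular at $t_0$, or at all times if $t_0=-\infty$. Put
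\[\|z\|_{j,t}=\sup_x\varpi^{-1}\sum_{i\le j}|\nabla^iz(x,t)|,\qquad\mm=\sup_{t_0\le t\le t_2}\|u_1-u_2\|_{2j_0,t}.\]
The constants $C$ below do not depend on $\delta$ or $\delta_*$.

\begin{lemma}\label{reg}
There are numbers $A_j^0$, independent of $(A_i)$, such that $\|u\|_{j,t}\le A^0_j+C_je^{-\gamma(t-t_0)}$. Moreover
\[\|u_1-u_2\|_{j,t}\le C_j\sup_{t_0\le t'\le t}\|u_1-u_2\|_{0,t'}+C_je^{-\gamma(t-t_0)} .\]
\end{lemma}

\begin{proof}
By \eqref{speed}, $\sigma(x,\cdot)$ increases at rate at least $c/2$. So for small $\delta_*$, $\rm(A_2)$ implies that the propagator of $\dot z=J(u(x,t))z$ decays exponentially, uniformly in $x$. The same is true if $J$ is averaged over the segment from $u_1$ to $u_2$. The weight $\varpi$ is nondecreasing in $t$, and $\log\varpi$ is Lipschitz in $x$.

Take first $z=u$ and then $z=u_1-u_2$, and argue by induction on $j$. The gradient estimate for the heat kernel bounds $\nabla^jz^I(\cdot,t)$ by the derivatives of $z$ of order less than $j$ on $[t-1,t]$, and by the data if $t<t_0+1$. The function $\nabla^jz^{II}$ solves the above ordinary differential equation, with a forcing controlled by $\nabla^jz^I$ and lower derivatives. Integrating this equation completes the induction.
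\end{proof}

We require $A_j\ge A_j^0$, and also that the functions $\Phi(\tilde\sigma)$ in Lemma \ref{short} be regular. From now on, regularity is used only through the bounds $\|u\|_{j,t}\le C_j$.

\begin{lemma}\label{far}
Where $|\sigma(x,t)|\ge\Lambda$, we have
\begin{align*}
|u-\Phi(\sigma)|&\le C\big(\delta^2+e^{-\gamma\Lambda}+e^{-\gamma(t-t_0)}\big)^{3/4}\varpi,\\
|u_1-u_2|&\le C\big(\delta+e^{-\gamma\Lambda}+e^{-\gamma(t-t_0)}\big)^{3/4}\mm\,\varpi .
\end{align*}
\end{lemma}

\begin{proof}
Suppose $\sigma(x,t)\le-\Lambda$. For $z=u$ or $z=u_1-u_2$, write $z_t=D\Delta z+f'({\bf0})z+F$. With $\Theta=\min\{1,e^{\gamma\sigma}\}$, we have $|F|\le C(\delta^2+\Theta)\varpi$ in the first case and $|F|\le C(\delta+\Theta)\mm\varpi$ in the second. For $t'\le t$, \eqref{speed} gives
\[\varpi(x',t')\le\varpi(x,t)\,e^{\eta|x-x'|-(1-o(1))c\eta(t-t')},\qquad\Theta(x',t')\le e^{-\gamma\Lambda+\gamma|x-x'|}.\]
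Take this $\gamma$ small compared with the one in Lemma \ref{spec}(ii). Duhamel's formula then gives the stated bounds for $z$ in $L^2(B_1(x))$, with exponent $1$. Interpolation with the bounds on higher derivatives gives the pointwise bounds with exponent $3/4$. Note also that $|\Phi(\sigma)|\le Ce^{-\gamma\Lambda}\varpi$ at $(x,t)$.

If $\sigma(x,t)\ge\Lambda$, argue in the same way with $f'(\bK)$, with $u-\bK$ in place of $u$, and with $\Theta=\min\{1,e^{-\gamma\sigma}\}$. Now $\Theta(x',t')\le e^{-\gamma\Lambda+\gamma|x-x'|+2c\gamma(t-t')}$.
\end{proof}

Let $\cD=\{1-ct_2\le\theta\le s_*-S\}$. We take $S$ large and $\e$ small, so that $R\ge r_0$ on $\cD$ for a large $r_0$. Let $x\in\cD$ and $t=-\theta(x)/c$. By interpolation, $u(x,t+\cdot)$ is close to $\Phi(c\,\cdot)$ in $C^1$ near $0$. So there is a unique time $\tau(x)$ near $t$ at which $\ell\cdot u(x,\cdot)=\ell\cdot\Phi(0)$. It is smooth in $x$, and $|\tau-t|\le C|u(x,t)-\Phi(0)|\le C\delta$. Define
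\[\theta_u=-c\tau,\qquad q_u=e^{\kappa(\theta_u-\theta)} .\]

\begin{lemma}\label{near}
If $\delta_1$ and $\delta_*$ are small, then on $\cD$,
\[
R^{9/4}|\cL q_u|+R|\nabla q_u|\le C,\qquad R^{9/4}|\cL(q_{u_1}-q_{u_2})|+R|\nabla(q_{u_1}-q_{u_2})|\le C\mm .
\]
(If $R=\infty$, this means that the derivatives vanish.) Let $t_0+S/c\le t'\le t_2-2/c$ and $|\sigma(x',t')|\le\Lambda$. Let $x$ be a point of $\partial\Omega_{t'+1/c}$ nearest to $x'$. Then at $(x',t')$,
\begin{align}
\big|u-\Phi\big(\theta(x')+ct'+\kappa^{-1}\log q_u(x)\big)\big|&\le C_\Lambda/R(x),\label{n1}\\
|u_1-u_2|&\le C_\Lambda\big(|q_{u_1}-q_{u_2}|(x)+\mm/R(x)\big).\label{n2}
\end{align}
\end{lemma}

\begin{proof}
Fix $x\in\cD$, put $\nu=\nabla\theta(x)/|\nabla\theta(x)|$, and let $r=R(x)/(10\sqrt N)$. If $R=\infty$, let $r$ be arbitrarily large. Shift each $u_i$ in time by its own arrival time $\tau_i(x)$, and pass to the moving coordinates centered at $x$ with direction $\nu$. Since $R^2\le\delta_1s$, the cylinder $Q_r$ corresponds to times in $[t_0,t_2]$.

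By Lemma \ref{flat}, $\theta+ct=\xi+O(\delta_1+\delta)$ on the balls of radius $4r$ about the axis of the cylinder. Hence $\sigma=\xi+O(\delta_1+\delta)$ and $|u_i-\Phi|_0\le C(\delta_1+\delta)$ in $Q_r$. Time derivatives are controlled through \eqref{rd}. So Lemma \ref{reg} and interpolation give $|u_i-\Phi|_{j_0+1}\le\delta_0$ if $\delta_1$ and $\delta_*$ are small. Also $|\tau_1-\tau_2|\le C\mm$, so the shifted solutions differ by at most $C\mm$ in $|\cdot|_{j_0}$.

Corollary \ref{cor} therefore applies to $(u_1,u_2)$ and to $(u,\Phi)$, and the functions $\vartheta_i$ there equal $\theta_{u_i}-\theta_{u_i}(x)$. By \eqref{Lid}, $\cL q_u=\kappa q_uE[\theta_u]$. With $|\nabla\theta(x)-\nu|\le C/R^2$, this gives the first two estimates. Estimates \eqref{n1} and \eqref{n2} follow from the last claim of Corollary \ref{cor} and the case $a=0$ of Lemma \ref{flat}, after undoing the time shifts.
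\end{proof}

\begin{proposition}\label{core}
For each $\delta\in(0,\delta_*]$ there is $\e>0$ with the following property. Let a phase with $s_*<\infty$ be $\e$-admissible up to $t_1$, and let $u(\cdot,t_0)$ be regular and $\e$-close to $\Omega_{t_0}$. Then $u(\cdot,t)$ is $\delta$-close to $\Omega_t$ for $t_0\le t\le t_1$.
\end{proposition}

\begin{proof}
We choose $\Lambda$, $r_0$, $S$ and $\e$ in this order. By Lemma \ref{short} and \eqref{speed}, $u$ is $o(1)$-close to $\Omega_t$ up to the time $\min\{t_1,t_0+2S/c\}$. In particular $q_u=1+o(1)$ on $\{s=S\}$.

Suppose that $u$ is $\delta$-close up to some $t_2\in[t_0+2S/c,t_1)$. Lemma \ref{near} and \eqref{mp2} give
\[|q_u-1|\le o(1)+C\big(r_0^{-1/4}+S^{-1/8}\big)\qquad\text{on }\cD .\]
Let $t'=t_2-2/c$. Where $|\sigma|\le\Lambda$, use \eqref{n1} and $\sigma=\theta+ct'+o(1)$. Elsewhere use Lemma \ref{far}. We find that $u(\cdot,t')$ is $\delta'$-close to $\Omega_{t'}$, with
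\[\delta'=C\big(\delta^2+e^{-\gamma\Lambda}+e^{-\gamma S}\big)^{3/4}+C_\Lambda\big(r_0^{-1/4}+S^{-1/8}\big)+o(1).\]
By Lemma \ref{short} with $T=3/c$, $u$ is $C(\delta'+o(1))$-close up to the time $\min\{t_1,t_2+1/c\}$. This is less than $\delta$ if $\delta_*$ is small and the constants are chosen in the stated order. The choices do not depend on $t_2$, so the claim follows by induction.
\end{proof}

\subsection{Proofs of the theorems}

\noindent{\bf Proof of Theorem \ref{T3}.} Use Lemma \ref{short} and \eqref{layer} on $[0,1/c]$. During this time the bounds $A_j$ are replaced by larger ones depending only on $(A_i)$. Then apply Proposition \ref{core} to the phase $(\theta_\Omega,0)$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T1}.} It suffices to prove (i) and (ii) for finite $t_1$, since uniqueness then allows $t_1\to\infty$. The flatness of $\Omega^\mu_t$ was noted in Section 4.1. For the phase $(\theta_\mu,\infty)$, the definition of $q_u$ and \eqref{n1} show that \eqref{trace} is equivalent to
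\begin{equation}\label{trace2}
q_u\to1\qquad\text{as }\min\{\theta_\mu,R\}\to\infty .
\end{equation}

\emph{Step 1: existence.} Let $u^i$ be the solution with $u^i(\cdot,-i)=\Phi(\tilde\sigma)$, where $\tilde\sigma$ is the mollified signed distance of $\Omega^\mu_{-i}$. Apply Proposition \ref{core} with $s_*=1+ci$. For small $\e$, $u^i$ is $\delta$-close to $\Omega_t^\mu$ on $[-i,t_1]$. By Lemma \ref{reg}, a subsequence converges to a solution $U_\mu$ which is regular and $\delta$-close at each time.

To prove \eqref{trace2}, let $R_\infty$ and $B_\infty$ refer to $s_*=\infty$, and fix a large $S$. Consider points of $\{s=S\}$, for any $i$, along which $R_\infty\to\infty$. Seen from these points, the data converge locally uniformly to a planar front. So do the solutions on bounded time intervals, and hence $q_{u^i}\to1$. Therefore
\[|q_{u^i}-1|\le H:=S^{-1/8}+C_SB_\infty\qquad\text{on }\{s=S\},\]
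with $C_S$ independent of $i$. The function $H$ is superharmonic. Apply \eqref{mp1} and let $i\to\infty$:
\[|q_{U_\mu}-1|\le CS^{-1/8}+C'_SR_\infty^{-1/4}+Ce^{-\kappa(\theta_\mu+ct_1)} .\]
Since $S$ is arbitrary, \eqref{trace2} follows.

\emph{Step 2: uniqueness.} Let $u_1,u_2$ be regular and $\delta_*$-close to $\Omega^\mu_t$ for $t\le t_1$, and let both satisfy \eqref{trace2}. Take $s_*=\infty$ and $t_2=t_1$. Lemma \ref{near} and \eqref{mp2} with $b=\infty$ give $|q_{u_1}-q_{u_2}|\le C\mm\,r_0^{-1/4}$. By \eqref{n2} and Lemma \ref{far}, for $t\le t_1-2/c$,
\[\|u_1-u_2\|_{0,t}\le\beta\mm,\qquad\beta=C(\delta_*+e^{-\gamma\Lambda})^{3/4}+C_\Lambda r_0^{-1/4}.\]
Gronwall's inequality on $[t_1-2/c,t_1]$ and Lemma \ref{reg} give $\mm\le C\beta\mm$. Choose $\delta_*$ small, then $\Lambda$ and $r_0$ large, and finally $\e$ small. Then $C\beta<1$ and $u_1=u_2$.

\emph{Step 3: $U_\mu$ determines $\mu$.} Since $\Phi(0)\notin\{{\bf0},\bK\}$, there is $C_0$ such that, for small $\delta_*$,
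\begin{equation}\label{C0}
|\Phi(\xi)-\Phi(0)|\le2\delta_*\quad\Longrightarrow\quad|\xi|\le C_0 .
\end{equation}
Suppose $U_\mu=U_{\mu'}$. By \eqref{C0}, $|\theta_\mu-\theta_{\mu'}|\le C$ wherever either function is at least $-ct_1$. Let $\min\{\theta_\mu,R\}\to\infty$ along a sequence of points. Then $|\nabla\theta_{\mu'}|\to1$ as well, by compactness and the half-space criterion in \eqref{dirac}. As $\Phi$ is not periodic, \eqref{trace} for both measures gives $\theta_\mu-\theta_{\mu'}\to0$.

Now apply \eqref{mp1} to $q=e^{\kappa(\theta_{\mu'}-\theta_\mu)}-1$, with $M=0$ and $b=\infty$. It shows that $e^{\kappa\theta_{\mu'}}-e^{\kappa\theta_\mu}$ is bounded on $\{\theta_\mu\ge-ct_1\}$, and hence on $\R^N$. A bounded solution of $\Delta w=\kappa^2w$ vanishes, so $\mu=\mu'$.

\emph{Step 4: Theorem \ref{T3} applies from any initial time.} Let $u$ be as in (ii), with $\e'$-flat sets $\Omega'_t$. Fix a small $\delta'\le\delta_*$, and a small $\e_1$ for which Theorem \ref{T3} holds with $\delta'$. For $t_*<t_1-1/c$ put $\theta=\theta_{\Omega'_{t_*}}$. We claim that, if $\e'$ is small independently of $t_*$, then
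\begin{equation}\label{cl}
|\nabla\theta|\ge1-\e_1\quad\text{on }\{-cT\le\theta\le-1\},\qquad\text{for }T=t_1-t_* .
\end{equation}
Suppose not, and let $T<t_1-t_*$ be maximal with this inequality. By \eqref{layer}, $T\to\infty$ as $\e'\to0$. Put $\Sigma=\{\theta=-cT\}$. Points at slightly lower levels are close to $\Sigma$, because the mean of $e^{\kappa\theta}$ over a sphere of radius $\rho$ is at least $1+\gamma\rho^2$ times its value at the center. Also $\nabla^2\theta$ is bounded near $\Sigma$. So maximality gives a point $x\in\Sigma$ with $|\nabla\theta(x)|\le1-\e_1/2$.

By Theorem \ref{T3}, $|u-\Phi(0)|\le\delta'$ on $\Sigma$ at the time $t_*+T$. By \eqref{C0}, $\Sigma$ lies within distance $C_0$ of $\partial\Omega'_{t_*+T}$. Hence, inside the ball $B(x,1/(2\e'))$, $\Sigma$ lies in a slab of half-width $2C_0+1$ centered at $x$. The set $\{\theta>-cT\}$ is as flat as we wish when $\e_1$ is small. So $\{\theta<-cT\}$ contains a point near $x$ outside the slab. It therefore contains one whole component of the ball minus the slab.

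If this happened for a sequence $\e'\to0$, compactness would give a function $\theta_\mu$ that is bounded above on a half-space and has $|\nabla\theta_\mu(0)|<1$. This contradicts \eqref{dirac} and proves \eqref{cl}.

\emph{Step 5: the measure.} Put $\theta^i=\theta_{\Omega'_{-i}}+ci$. By Step 4, $u(\cdot,t)$ is $\delta'$-close to $\{\theta^i+ct>0\}$ for $-i\le t\le t_1$. By \eqref{C0}, $\theta^i$ is bounded at a fixed point of $\partial\Omega'_{t_1}$. So a subsequence converges in $C^2_{\rm loc}$ to some $\theta_{\mu'}$ with $\mu'\in\cM(\e_1,t_1)$. The gradients do not degenerate on the fronts, so the signed distances converge too. Thus $u$ is $\delta'$-close to $\Omega^{\mu'}_t$ for all $t\le t_1$, and it is regular by Lemma \ref{reg}.

Work with the phase $(\theta_{\mu'},\infty)$. For large $b$, an exhaustion gives a solution $H_b$ of $\cL H_b=0$ in $\{\theta_{\mu'}<b\}$ which equals $q_u$ on the boundary and satisfies $|H_b-1|\le C\delta'$. By Lemma \ref{near} and \eqref{mp1},
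\begin{equation}\label{qH}
|q_u-H_b|\le CR^{-1/4}+Ce^{-\kappa(\theta_{\mu'}+ct_1)} .
\end{equation}
Let $H$ be a limit of $H_b$ as $b\to\infty$. By \eqref{Lid}, $He^{\kappa\theta_{\mu'}}$ is a positive solution of $\Delta w=\kappa^2w$ in $\R^N$. So it equals $e^{\kappa\theta_\mu}$ for some $\mu$, and $|\theta_\mu-\theta_{\mu'}|\le C\delta'$.

Uniqueness of the representing measure gives $\mu'/2\le\mu\le2\mu'$. Hence the variances $1-|\nabla\theta_\mu|^2$ and $1-|\nabla\theta_{\mu'}|^2$ are comparable. Each of them also changes by a bounded factor over unit distances. It follows that $\mu\in\cM(C\e_1,t_1)$, and that $u$ is $C\delta'$-close to $\Omega_t^\mu$. By Lemma \ref{reg} it is regular relative to these sets, and by \eqref{qH} it satisfies \eqref{trace2} for $\mu$. Choosing $C\delta'\le\delta_*$ and $C\e_1\le\e$, we obtain $u=U_\mu$ from Step 2. Together with Step 3, this proves (ii).

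\emph{Step 6: proof of} (iii). As for any logarithmic Laplace transform, the closure of the range of $\nabla\theta_\mu$ is the convex hull of the support of $\mu$. This hull avoids the open ball of radius $1-\e$ exactly when the support lies in a cap as stated. By uniqueness, $U_\mu(x+a,t+\tau)=U_{\mu'}(x,t)$ with $d\mu'=e^{\kappa(\nu\cdot a+c\tau)}d\mu$. Take $a=-c'\tau e$ and use Step 3. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T2}.} For small $\e$, Proposition \ref{core} shows that $u$ and $U_\mu$ are $\delta_*$-close to $\Omega^\mu_t$ for all $t\ge0$. Fix $t_0>0$, take $s_*=1-ct_0$ and $t_2=\infty$, and let $\mm(t_0)$ be the quantity $\mm$ for the pair $(u,U_\mu)$.

By Duhamel's formula and dominated convergence, $(u-U_\mu)/\varpi\to0$ as $|x|\to\infty$, locally uniformly in time. So $q=q_u-q_{U_\mu}$ tends to $0$ at infinity on $\{s=S\}$. Fix $y_0$ with $s(y_0)=0$. For each $\beta'>0$ there is $C'$ such that
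\[|q|\le H:=\beta'+C'G(\cdot-y_0)e^{-\kappa\theta_\mu}\qquad\text{on }\{s=S\},\]
and $\cL H=0$ in $\cD$. Since $|\nabla\theta_\mu|\le1$, we have $H-\beta'=O(|x|^{-(N-1)/2})$. Now \eqref{mp1} with $a=-\infty$, \eqref{n2} and Lemma \ref{far} give
\[\limsup_{t\to\infty}\|u-U_\mu\|_{0,t}\le\big(\beta+C_\Lambda S^{-1/8}\big)\mm(t_0),\]
with $\beta$ as in Step 2 above. By Lemma \ref{reg}, $\lim_{t_0\to\infty}\mm(t_0)$ is at most $C$ times the left side. The factor can be made smaller than $1/C$, so the left side vanishes. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T4}.} Let $\rho=\dist(x,\Omega)$ be large, and let $\nu$ point from $x$ to the nearest point of $\overline\Omega$. By convexity, any $y\in\Omega$ with $\nu\cdot(y-x)\le(1-\beta)|y-x|$ has $|y-x|\ge\rho/(1-\beta)$. The contribution of such points to $e^{\kappa\theta_\Omega}$ is exponentially smaller than that of a unit ball near the nearest point. So $|\nabla\theta_\Omega|\to1$ as $\rho\to\infty$, uniformly in $\Omega$. With \eqref{layer}, this shows that Theorem \ref{T3} applies with $T=\infty$, and that $R\to\infty$ as $|x|\to\infty$.

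Let $H_S$ be the bounded solution of $\cL H_S=0$ in $\{s>S\}$ with boundary values $q_u$. By \eqref{mp1},
\[|q_u-H_S|\le C\big(R^{-1/4}+S^{-1/8}\big).\]
Outside a ball, both $e^{\kappa\theta_\Omega}$ and $H_Se^{\kappa\theta_\Omega}$ have the form $G*F$ with $F$ compactly supported. As $\rho\to\infty$,
\[(G*F)(\rho\zeta)/G(\rho\zeta)\to\int e^{\kappa\zeta\cdot y}F(y)\,dy\qquad\text{uniformly in }\zeta\in S^{N-1}.\]
Since $S$ is arbitrary, $q_u(\rho\zeta)$ converges uniformly to a continuous positive function of $\zeta$. Finally, $G(x)\sim C|x|^{-(N-1)/2}e^{-\kappa|x|}$, and $|x|\sim ct$ near the front. The theorem follows from \eqref{n1}, because $(N-1)/(2\kappa)=(N-1)d_\perp/c$. \qed

\section{Applications}

We call a matrix \emph{stable} if its eigenvalues have negative real parts.

\subsection{The buffered system and the epidemic model}

\begin{proposition}\label{coop}
Assume $\rm(A_0)$ and that all components of $\Phi'$ are positive. Suppose that the off-diagonal entries of $f'(\Phi(\xi))$ are nonnegative, and positive on a fixed irreducible pattern. If $D\eta^2-c\eta+f'({\bf0})$, $f'(\bK)$ and $J({\bf0})$ are stable, then $\rm(A_1)$ and $\rm(A_2)$ hold.
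\end{proposition}

\begin{proof}
A principal submatrix of a stable cooperative matrix is stable, which gives $\rm(A_2)$. The symbols of $L_k$ at $\mp\infty$ arise from the first two matrices by adding diagonal matrices with nonpositive real part. So they are uniformly stable, and the spectrum of $L_k$ in $\Re\lambda\ge0$ consists of poles of the resolvent. This part of the spectrum is bounded, by the first paragraph of the proof of Lemma \ref{spec}.

The semigroup $e^{tL_k}$ is positive and irreducible. Suppose that its spectral bound is nonnegative. By Perron--Frobenius theory \cite[Chapter C-III]{Na}, the bound is then an algebraically simple eigenvalue with positive eigenfunction and positive adjoint eigenfunction. The boundary spectrum is cyclic and bounded, so it reduces to this point.

For $k=0$, pairing with $\Phi'$ shows that the bound is $0$. Thus $\Psi$ is positive and $d_\perp>0$. For $k\ne0$, pairing a positive eigenfunction with $\Psi$ shows that its eigenvalue is negative. So the spectral bound of $L_k$ is negative.
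\end{proof}

Consider \eqref{mA} with $g(u)=u(u-a)(1-u)$, $0<a<1$. Consider also \eqref{mB} with $g'>0$ on $(0,\infty)$ and three equilibria, of which the outer two are linearly stable. In both cases the end states are stable, so we can take $\eta=0$. Monotone fronts are constructed in \cite{TS,XZ,VVV}, and along them both off-diagonal entries of $f'$ are positive. Whenever the speed of such a front is nonzero, Theorems \ref{T1}--\ref{T4} apply to it, for $d_2>0$ and for $d_2=0$. If the speed is negative, one first exchanges the end states.

\subsection{Activator-inhibitor systems}

Consider \eqref{mC} with $d_2=0$ and $\alpha_1,\alpha_2>0$, for two choices of $g$.
\begin{itemize}
\item The bistable function $g=u(1-u)(u-a)$ with $0<a<1/2$. Here $\eta=0$.
\item The monostable function $g=u(1-u)(1+2\lambda^2u)$ with $\lambda>1$. The scalar equation has the pushed front $(1+e^{-\lambda\xi})^{-1}$ with speed $\lambda+1/\lambda$. Here we take $\eta\in(1/\lambda,\lambda)$.
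\end{itemize}
For $\beta=0$ the operator $L_k$ is triangular. Its first block is covered by Proposition \ref{coop} with $m=1$, and its second block is $-c\partial_\xi-\alpha_2$. So $\rm(A_0)$--$\rm(A_2)$ hold with $d_\perp=1$.

They persist for small $\beta>0$. Indeed, the simple zero eigenvalue allows us to continue $(\Phi,c)$ by the implicit function theorem, in a slightly stronger weighted space. Then $\rm(A_1)$ persists for large $|\lambda|+|k|$ by the block estimate in Lemma \ref{spec}, near $(0,0)$ because $d_\perp>0$, and in between by continuity. Thus Theorems \ref{T1}--\ref{T4} hold for these systems, which are both non-cooperative and partially degenerate.

If $D$ is the identity, then $L_k=L_0-|k|^2$, and $\rm(A_1)$ reduces to spectral stability on the line. As noted in \cite{RW}, this covers the fast pulses of the doubly diffusive FitzHugh--Nagumo system studied by Cornwell and Jones \cite{CJ}.

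\section{Conclusion and discussion}

Among weakly curved fronts, the description of entire solutions by measures does not depend on the comparison principle. Spectral stability of one planar front is enough, and the system enters the leading-order geometry only through $c$ and $d_\perp$.

Two limitations should be stated. First, we do not treat fronts that meet at a large angle. Assumptions $\rm(A_0)$--$\rm(A_2)$ involve $f$ only near the range of $\Phi$, and we do not expect them to determine the outcome of such a collision. Second, pulled monostable fronts, including those combined in \cite{WW}, do not satisfy $\rm(A_0)$--$\rm(A_1)$, and neither do standing fronts. An analogue of Theorem \ref{T1} for these fronts in general systems is not proved here.

\end{document}
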